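\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Minimal systems and the conjugacy problem]{Extensions of minimal systems and applications to the conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05, 03E15, 54H05, 46L35}
\keywords{minimal actions, almost one-to-one extensions, topological conjugacy, Borel reducibility}

\begin{document}

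\begin{abstract}
We determine the complexity of topological conjugacy for minimal dynamical systems. Let $G$ be any countably infinite group. We show that conjugacy of free minimal actions of $G$ on compact metric spaces is a complete orbit equivalence relation, and that conjugacy of free minimal actions of $G$ on the Cantor set is Borel complete. For $G=\Z$ this answers questions of Sabok and of Gao. As in work of Deeley, Putnam and Strung, a prescribed compact space is placed in a minimal system along a closed set that meets each orbit at most once. We take this set to lie over an orbit of a profinite group of automorphisms, which allows homeomorphisms of the prescribed space to be extended to conjugacies. It also follows that every Polish group is a quotient of a closed subgroup of the automorphism group of a single free minimal action of $G$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

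\section{Introduction}

An action of a group on a compact metric space is minimal if all of its orbits are dense. Two actions are conjugate if there is an equivariant homeomorphism between them. Every action contains a minimal one, so it is natural to try to classify the minimal actions up to conjugacy.

The difficulty of a classification problem can be measured by Borel reducibility, and here there are two general upper bounds. Conjugacy of actions on compact metric spaces is no harder than the \emph{complete orbit equivalence relation}, the most complicated relation induced by a Borel action of a Polish group. Conjugacy of actions on the Cantor set is no harder than isomorphism of countable graphs, and relations of exactly that complexity are called \emph{Borel complete}. Without minimality both bounds are attained \cite{Zie, CG}. The proofs make free use of fixed points and closed invariant subsets, which are not available in the minimal case. This leads to two questions, associated with Gao and with Sabok respectively; see \cite{Open, Kaya, LP}.

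\begin{question}\label{q1}
Is conjugacy of minimal homeomorphisms of the Cantor set Borel complete?
\end{question}

\begin{question}\label{q2}
Is conjugacy of minimal homeomorphisms of compact metric spaces a complete orbit equivalence relation?
\end{question}

The strongest earlier results known to us are the following. For the Cantor set, Kaya showed that equality of countable sets of reals is a lower bound \cite{Kaya}. Recently, Deka, Garc\'ia-Ramos, Kasprzak, Kunde and Kwietniak showed that the relation is not Borel \cite{DGKKK}. For general compact metric spaces, Li and Peng showed that there is no classification by countable structures \cite{LP}, and Peng obtained the same conclusion on the torus \cite{Peng}. None of these results identifies the complexity. We answer both questions affirmatively, and we do so for every acting group.

\begin{theorem}\label{main}
Let $G$ be a countably infinite group.
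\begin{enumerate}
\item Conjugacy of free minimal actions of $G$ on compact metric spaces is a complete orbit equivalence relation.
\item Conjugacy of free minimal actions of $G$ on the Cantor set is Borel complete.
\end{enumerate}
Both statements remain true if the word ``free'' is omitted.
\end{theorem}

Our starting point is an idea of Deeley, Putnam and Strung \cite{DPS}. Building on constructions of Floyd \cite{Floyd} and of Gjerde and Johansen \cite{GJ}, they place a prescribed space $Y$ in a fibre of an almost one-to-one extension of minimal systems. The copy of $Y$ meets each orbit at most once, so invariant measures do not see it. Its topology can nevertheless be detected, in their case through the $K$-theory of an orbit-breaking subalgebra. We insert $Y$ in the same manner, and we recover the space itself as a homoclinic class. Conjugate systems therefore come from homeomorphic spaces.

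The converse is the real difficulty. The extension depends on many choices, and these cannot be made naturally in $Y$: a homeomorphism of $Y$ may have fixed points, while a nontrivial automorphism of a minimal system has none. We deal with this by inserting a copy of $Y$ over every point of an orbit of a group $C=\prod_n C_n$ of automorphisms, where the $C_n$ are finite groups. At the $n$th scale of approach to this orbit, a homeomorphism of $Y$ is imitated by a translation of $C_n$. The translations can be chosen independently at different scales, and together they define an automorphism. The use of a product of finite groups to imitate an arbitrary permutation, up to errors in finitely many coordinates, comes from work of Laskowski and Ulrich in model theory \cite{LU}. Ours is an approximate, topological version of their device.

We collect definitions and quoted results in Section~\ref{Sect:Prelim}. The minimal systems are built in Section~\ref{Sect:Min}, under an approximation hypothesis on $Y$ that is verified for two classes of examples in Section~\ref{Sect:Models}. In Section~\ref{Sect:App} we prove Theorem~\ref{main} and draw some consequences for $\mathrm{C}^*$-algebras and automorphism groups.

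\section{Preliminaries}\label{Sect:Prelim}

Throughout, $G$ is a countably infinite group with identity $e$. We write $\N=\{1,2,\dots\}$, and $Q=[0,1]^{\N}$ is the Hilbert cube. All metrics are denoted by $d$ and are bounded by $1$.

A \emph{$G$-system} is a nonempty compact metric space with an action of $G$ by homeomorphisms. It is \emph{free} if every point has trivial stabilizer. A free minimal $G$-system is infinite and has no isolated points, so it is a Cantor set if it is zero-dimensional. For a compact space $A$, the group $G$ acts on $A^G$ by
\[
(gx)(g')=x(g'g).
\]
A \emph{subshift} is a nonempty closed invariant subset of $\{0,1\}^G$. By a theorem of Gao, Jackson and Seward \cite{GJS}, there is a free subshift over $G$. Any minimal subset of it is a free minimal subshift.

Two points $x,x'$ of a $G$-system are \emph{homoclinic} if $d(gx,gx')\to0$ as $g$ leaves every finite subset of $G$. This is an equivalence relation that does not depend on the metric, and continuous equivariant maps preserve it. We give each \emph{homoclinic class} the subspace topology. A conjugacy then maps homoclinic classes homeomorphically onto homoclinic classes. Points $x,x'\in A^G$ are homoclinic precisely when $d(x(g),x'(g))\to0$. In particular, the homoclinic classes of a subshift are countable.

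Let $E$ and $F$ be equivalence relations on standard Borel spaces. A \emph{Borel reduction} of $E$ to $F$ is a Borel map $f$ such that $x\mathrel{E}x'$ if and only if $f(x)\mathrel{F}f(x')$. See \cite{Gao} for background. Spaces of nonempty closed subsets carry the Hausdorff metric. We use two benchmarks.

\begin{theorem}\label{benchmarks}
\leavevmode
\begin{enumerate}
\item \textup{(Zielinski \cite{Zie})} Homeomorphism of nonempty closed subsets of $Q$ is a complete orbit equivalence relation.
\item \textup{(See \cite{FS} and \cite[Chapter 13]{Gao})} Isomorphism of graphs with vertex set $\N$ is Borel complete.
\end{enumerate}
\end{theorem}

As usual, $G$-systems are parametrized by the closed invariant subsets of $Q^G$. An embedding $\iota:X\to Q$ identifies $x\in X$ with $(\iota(gx))_{g\in G}$. Cantor systems are parametrized in the same way by the perfect closed invariant subsets of $(\{0,1\}^{\N})^G$. One may equally use actions on a fixed Cantor set, because a perfect subset of the Cantor set has a canonical homeomorphism with $\{0,1\}^{\N}$ that depends on the subset in a Borel way.

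The upper bounds in Theorem~\ref{main} are known. A $G$-system is a compact metric space with countably many closed relations, namely the graphs of the group elements. Isomorphism of such structures is Borel reducible to an orbit equivalence relation \cite{RZ}. By Stone duality, a Cantor $G$-system is determined by a countable Boolean algebra with an action of $G$, which is a countable structure. It therefore suffices to reduce the two relations of Theorem~\ref{benchmarks} to conjugacy of free minimal systems of the appropriate kind.

\section{Minimal systems}\label{Sect:Min}

The construction has three steps. We first choose a Cantor system with few homoclinic pairs. We then extend it so that a given profinite group acts by automorphisms. Finally, we insert copies of a space $Y$ over one orbit of that group.

\subsection{A base with small homoclinic classes}

When $G=\Z$, an odometer satisfies the next lemma.

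\begin{lemma}\label{base}
There are a free minimal Cantor $G$-system $Z$ and a point $z_0\in Z$ such that every homoclinic class of $Z$ is countable and the class of $z_0$ is $\{z_0\}$.
\end{lemma}

\begin{proof}
Let $S$ be a free minimal subshift, let $s_0\in S$, and let $L$ be the homoclinic class of $s_0$. If $L=\{s_0\}$, we are done. Otherwise, let $(s_j)_{j\geq1}$ be a sequence in $L\setminus\{s_0\}$ in which each point of this set occurs infinitely often. Choose $w\in S$ outside the countable set $GL$.

Fix $j$ and a clopen neighbourhood $U$ of $w$. There are infinitely many $g$ with $gs_0\in U$, and all but finitely many of them also satisfy $gs_j\in U$. Using smaller and smaller neighbourhoods, we can therefore choose distinct elements $g_j\in G$ such that the points $g_js_0$ and $g_js_j$, for $j\geq 1$, are pairwise distinct and converge to $w$. These points form a closed discrete subset of the zero-dimensional locally compact metric space $S\setminus\{w\}$. Hence there is a continuous function $\chi:S\setminus\{w\}\to\{0,1\}$ with
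\[
\chi(g_js_0)=0,\qquad \chi(g_js_j)=1\qquad (j\geq1).
\]
Let $Z$ be a minimal subset of the nonempty closed invariant set
\[
\{(s,\varepsilon)\in S\times\{0,1\}^G \mid \varepsilon(g)=\chi(gs)\text{ whenever }gs\neq w\}.
\]
The projection $Z\to S$ is onto, is at most two-to-one, and is one-to-one over $S\setminus Gw$. So $Z$ is free and its homoclinic classes are countable.

Let $z_0$ be the unique point over $s_0$. Any other point homoclinic to $z_0$ would lie over some $s\in L\setminus\{s_0\}$. Its second coordinate would then differ from that of $z_0$ at $g_j$ for each of the infinitely many $j$ with $s_j=s$. This is impossible for a homoclinic pair.
\end{proof}

We fix $Z$ and $z_0$ for the rest of the paper. The next lemma arranges each orbit of $Z$ as a forest.

\begin{lemma}\label{forest}
There are clopen sets $Z=V_1\supsetneq V_2\supsetneq\cdots$ with intersection $\{z_0\}$, and a locally constant map $\lambda:Z\setminus\{z_0\}\to G$, such that the map $r(z)=\lambda(z)z$ has the following properties.
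\begin{enumerate}
\item $r(V_n\setminus V_{n+1})\subseteq V_{n+1}$ for every $n$.
\item Every point of $Gz_0$ reaches $z_0$ after finitely many applications of $r$.
\item For every $n$ there is $o_n\in V_n\setminus V_{n+1}$ with $r(o_n)=z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Gz_0=\{p_1,p_2,\dots\}$. Suppose that $V_1,\dots,V_n$ have been chosen, and that $\lambda$ has been defined on $Z\setminus V_n$ in accordance with (1). Starting from $p_n$ and applying $r$ repeatedly, we arrive at a first point in $V_n$. If this point is not $z_0$, call it $o_n$. If it is $z_0$, let $o_n$ be any point of $Gz_0\cap V_n$ other than $z_0$.

Choose a clopen neighbourhood $V_{n+1}\subseteq V_n\setminus\{o_n\}$ of $z_0$ with diameter less than $1/n$. By minimality, finitely many sets $g_1^{-1}V_{n+1},\dots,g_m^{-1}V_{n+1}$ cover $Z$, and we may assume that $g_1o_n=z_0$. For $z\in V_n\setminus V_{n+1}$, let $\lambda(z)$ be the first $g_i$ with $g_iz\in V_{n+1}$. This gives (1) and (3) at stage $n$, and ensures that $p_n$ reaches $z_0$.
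\end{proof}

For $z\neq z_0$, let $n(z)$ be the integer $n$ with $z\in V_n\setminus V_{n+1}$. This function is locally constant, and $n(z)\to\infty$ as $z\to z_0$.

\subsection{Adding a profinite group of automorphisms}

It is known that compact metrizable groups embed in automorphism groups of minimal $G$-systems \cite{GTWZ}. We need some additional control, so we give a direct construction in the spirit of generalized Morse sequences \cite{Keane}.

\begin{proposition}\label{groupext}
Let $C$ be a metrizable profinite group. There is a minimal subsystem $B\subseteq Z\times C^G$ with the following properties.
\begin{enumerate}
\item If $(z,x)\in B$ and $k\in C$, then $(z,kx)\in B$, where $(kx)(g)=kx(g)$.
\item The map $(z_0,x)\mapsto x(e)$ is a homeomorphism from the fibre of $B$ over $z_0$ onto $C$.
\item Every homoclinic class of $B$ is countable, and a point lying over $Gz_0$ is homoclinic only to itself.
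\end{enumerate}
\end{proposition}

\begin{proof}
Choose a sequence $(\gamma_n)$ in $C$ that has every element of $C$ as a cluster point. Let $\tilde B$ consist of the pairs $(z,x)\in Z\times C^G$ such that
\begin{equation}\label{rule}
x(g)=x\big(\lambda(gz)g\big)\,\gamma_{n(gz)}\qquad\text{whenever } gz\neq z_0 .
\end{equation}
This set is closed, because $\lambda$ and $n(\cdot)$ are locally constant on the open set $Z\setminus\{z_0\}$. It is invariant under $G$ and under left multiplication by $C$, and these two actions commute.

Since $Z$ is free, we may regard $x(g)$ as a value attached to the point $gz$. Equation \eqref{rule} then prescribes the value at a point $p\neq z_0$ in terms of the value at $r(p)$. By Lemma~\ref{forest}(2), the edges joining $p$ to $r(p)$ make $Gz_0$ into a tree with root $z_0$. Thus for each $c\in C$ there is exactly one $(z_0,x)\in\tilde B$ with $x(e)=c$.

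Let $B$ be a minimal subset of $\tilde B$. It projects onto $Z$, so it contains a point $(z_0,x)$. Write $o_n=u_nz_0$ with $u_n\in G$. Then $u_n(z_0,x)$ lies over $o_n$, and \eqref{rule} gives
\[
(u_nx)(e)=x(u_n)=x(e)\gamma_n .
\]
As $o_n\to z_0$, the cluster points of the sequence $u_n(z_0,x)$ fill the fibre of $\tilde B$ over $z_0$. This proves (2). For $k\in C$, the minimal sets $kB$ and $B$ both contain that fibre, so they are equal. This proves (1).

Suppose that $(z,x)$ and $(z,x')$ are homoclinic points of $B$ over the same $z$. By \eqref{rule}, the function $gz\mapsto x'(g)x(g)^{-1}$ is constant on each component of the graph on $Gz$ whose edges join $p$ to $r(p)$. Every component is infinite. Indeed, $Gz_0$ is a single component, and on any other orbit the points $p,r(p),r^2(p),\dots$ are distinct by Lemma~\ref{forest}(1). Since $x'(g)x(g)^{-1}$ tends to the identity of $C$, we conclude that $x=x'$. So the projection $B\to Z$ is injective on each homoclinic class, and (3) follows from Lemma~\ref{base}.
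\end{proof}

\subsection{Inserting a prescribed space}

The fibre of $B$ over $z_0$ is a closed set that meets each $G$-orbit at most once. We now replace each of its points, and each of their translates, by a copy of $Y$.

\begin{definition}\label{def:model}
Let $Y$ be a compact metric space and let $H$ be a subgroup of $\Homeo(Y)$. A \emph{finite model} for $(Y,H)$ is a sequence of finite groups $C_n$ and maps $\varphi_n:C_n\to Y$ such that
\begin{enumerate}
\item $d(y,\varphi_n(C_n))\to0$ for every $y\in Y$;
\item for every $h\in H$ there are elements $k_n\in C_n$ with
\[
\max_{c\in C_n} d\big(\varphi_n(k_nc),\,h(\varphi_n(c))\big)\longrightarrow0 .
\]
\end{enumerate}
\end{definition}

Note that $k_n$ is not required to depend multiplicatively on $h$.

Given a finite model, put $C=\prod_nC_n$ and let $B$ be the system of Proposition~\ref{groupext}. We regard $\varphi_n$ as a locally constant function on $C$ that depends only on the $n$th coordinate. Define
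\begin{equation}\label{defX}
X=\big\{(z,x,y)\in B\times Y^G \mid y(g)=\varphi_{n(gz)}(x(g))\text{ whenever }gz\neq z_0\big\}.
\end{equation}
This is a closed invariant set. If $z\notin Gz_0$, then exactly one point of $X$ lies over $(z,x)\in B$. If $gz=z_0$, then the coordinate $y(g)$ is arbitrary and all other coordinates are determined, so the fibre is a copy of $Y$. In particular,
\begin{equation}\label{fibre}
(z_0,x,y)\longmapsto (x(e),y(e))
\end{equation}
identifies the part of $X$ over $z_0$ with $C\times Y$.

\begin{proposition}\label{minimal}
The $G$-system $X$ is free and minimal.
\end{proposition}

\begin{proof}
It is free because it is an extension of $Z$. Let $M\subseteq X$ be nonempty, closed and invariant. Then $M$ projects onto $B$, so it contains every point of $X$ lying over $Z\setminus Gz_0$. By invariance, it remains to show that $M$ contains the point over $z_0$ corresponding to a given $(c,v)\in C\times Y$.

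The nonempty clopen set $V_n\setminus V_{n+1}$ is uncountable, so it contains a point $z_n\notin Gz_0$. By Definition~\ref{def:model}(1), we can change only the $n$th coordinate of $c$ to obtain $c^{(n)}\in C$ with $\varphi_n(c^{(n)})\to v$. Observe that $c^{(n)}\to c$. By Proposition~\ref{groupext}(1) there is a point $(z_n,x_n)\in B$ with $x_n(e)=c^{(n)}$. Its unique lift $(z_n,x_n,y_n)$ belongs to $M$, and $y_n(e)=\varphi_n(c^{(n)})$. Any cluster point of these lifts lies over $z_0$ and corresponds to $(c,v)$.
\end{proof}

The next proposition is the reason for introducing the group $C$.

\begin{proposition}\label{lift}
For every $h\in H$ there are $k\in C$ and an automorphism $\Phi$ of $X$ of the form $\Phi(z,x,y)=(z,kx,y')$, where $y'(g)=h(y(g))$ whenever $gz=z_0$.
\end{proposition}

\begin{proof}
Let $k=(k_n)$ be given by Definition~\ref{def:model}(2), and let $\delta_n$ be the maximum that appears there. Define $\Phi$ by
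\[
y'(g)=\begin{cases}
\varphi_{n(gz)}(kx(g)), & gz\neq z_0,\\
h(y(g)), & gz=z_0.
\end{cases}
\]
This is an equivariant bijection of $X$. By equivariance and compactness, it is a homeomorphism provided that $y'(e)$ is a continuous function on $X$. Continuity is clear on the open set where $z\neq z_0$. On that set we also have
\[
d\big(y'(e),h(y(e))\big)
=d\big(\varphi_{n(z)}(kx(e)),\,h(\varphi_{n(z)}(x(e)))\big)\leq\delta_{n(z)},
\]
and the right-hand side tends to $0$ as $z\to z_0$. Over $z_0$, the function $y'(e)$ agrees with $h(y(e))$, which is continuous on all of $X$. Hence $y'(e)$ is continuous at those points as well.
\end{proof}

We will encode a classification problem in the factors of the single system $X$. For a continuous map $q:Y\to Q$, let $X_q\subseteq B\times Q^G$ be the image of $X$ under
\[
\pi_q(z,x,y)=(z,x,q\circ y).
\]
We say that two maps defined on $Y$ \emph{have the same fibres} if they identify the same pairs of points.

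\begin{theorem}\label{machine}
Suppose that $(Y,H)$ has a finite model, and let $q,q'\in C(Y,Q)$.
\begin{enumerate}
\item $X_q$ is a free minimal $G$-system, and it depends continuously on $q$. If $q(Y)$ is zero-dimensional, then $X_q$ is a Cantor set.
\item If $q$ and $q'\circ h$ have the same fibres for some $h\in H$, then $X_q$ and $X_{q'}$ are conjugate.
\item If $q(Y)$ is uncountable, then $X_q$ has uncountable homoclinic classes, and each of them is homeomorphic to $q(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The system $X_q$ is a factor of $X$ and an extension of $Z$, so it is minimal and free. If $q_i\to q$ uniformly, then $\pi_{q_i}\to\pi_q$ uniformly, and so $X_{q_i}\to X_q$ in the Hausdorff metric. The last assertion holds because $X_q\subseteq B\times q(Y)^G$.

(2) Two distinct points of $X$ have the same image under $\pi_q$ exactly when they have the form $(z,x,y_1)$ and $(z,x,y_2)$, with
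\[
gz=z_0\quad\text{and}\quad q(y_1(g))=q(y_2(g))
\]
for some $g$. Let $\Phi$ be the automorphism associated to $h$ by Proposition~\ref{lift}. Then $\pi_q$ and $\pi_{q'}\circ\Phi$ identify the same pairs of points. Hence $\Phi$ induces an equivariant homeomorphism $X_q\to X_{q'}$.

(3) Consider the projection $X_q\to B$. If $b\in B$ lies over $Gz_0$, then its fibre is homeomorphic to $q(Y)$. Any two points of this fibre differ in at most one coordinate of $Q^G$, so they are homoclinic. Since $b$ is homoclinic only to itself, the fibre is an entire homoclinic class. Every other homoclinic class of $X_q$ therefore lies in the set where the projection is one-to-one. It injects into a homoclinic class of $B$, and so it is countable.
\end{proof}

Fix an embedding $\iota$ of $B\times Q$ in $Q$ that carries $B\times\{0,1\}^{\N}$ into $\{0,1\}^{\N}$. Then $(b,y)\mapsto(\iota(gb,y(g)))_{g\in G}$ is an equivariant embedding of $B\times Q^G$ in $Q^G$. Thus $q\mapsto X_q$ is a continuous map into the parameter space of Section~\ref{Sect:Prelim}. It takes maps $q$ with values in $\{0,1\}^{\N}$ into the parameter space of Cantor systems.

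\section{Finite models}\label{Sect:Models}

Finite models do not always exist. Any weak limit of the images under $\varphi_n$ of the uniform measures on $C_n$ is an $H$-invariant probability measure on $Y$. This obstruction disappears on passing to a cone, since almost all of the mass can be sent to the vertex. The proof below uses a gradual tapering of the kind familiar from Voiculescu's proof that cones are quasidiagonal \cite{Voi}.

For a compact metric space $W$, let $\Cone(W)$ be obtained from $W\times[0,1]$ by collapsing $W\times\{0\}$ to a point, the vertex. We denote points of the cone by $[w,t]$ and call $t$ the height. We regard $\Homeo(W)$ as a subgroup of $\Homeo(\Cone(W))$ by setting $h[w,t]=[h(w),t]$.

\begin{lemma}\label{cone}
For every nonempty compact metric space $W$, the pair $(\Cone(W),\Homeo(W))$ has a finite model.
\end{lemma}

\begin{proof}
Let $(w_j)$ be dense in $W$, and let $(h_i)$ be uniformly dense in $\Homeo(W)$ with $h_1=\id$. Let $F_n$ be the free group on $s_1,\dots,s_n$, with word length $|\cdot|$. It acts on $W$ by $s_i\mapsto h_i$. Since $F_n$ is residually finite, it has a finite quotient $F_n\to D_n$, $u\mapsto\bar u$, that is injective on the ball of radius $n+1$. Put $C_n=D_n\times\Z/n\Z$. For $1\leq j\leq n$, define
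\[
\varphi_n(\bar u,j)=\big[\,uw_j,\ 1-|u|/n\,\big]\qquad\text{if } |u|\leq n,
\]
and send all remaining elements of $C_n$ to the vertex. In particular, words of length $n$ or $n+1$ go to the vertex.

The image of $\varphi_n$ contains $\varphi_n(\bar s_1^{\,m},j)=[w_j,1-m/n]$ for $0\leq m\leq n$ and $j\leq n$. This gives condition (1) of Definition~\ref{def:model}.

Let $i\leq n$, let $k=(\bar s_i,0)$, and let $c\in C_n$. If $\varphi_n(c)$ and $\varphi_n(kc)$ are not both the vertex, then $c=(\bar u,j)$ for a word $u$ with $|u|\leq n$ and $|s_iu|\leq n$. In that case $\varphi_n(kc)$ and $h_i(\varphi_n(c))$ are represented by points of $W\times[0,1]$ with the same first coordinate, and with heights that differ by $1/n$. By uniform continuity of $W\times[0,1]\to\Cone(W)$, there are numbers $\epsilon_n\to0$, independent of $i$ and $c$, such that
\[
d\big(\varphi_n(kc),h_i(\varphi_n(c))\big)\leq\epsilon_n .
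\]
Given $h\in\Homeo(W)$, choose $i_n\leq n$ with $h_{i_n}\to h$ uniformly. Then $k_n=(\bar s_{i_n},0)$ satisfies condition (2).
\end{proof}

Cones are of no use when we want Cantor systems. For those we work with the Polish group $S_\infty$ of all permutations of $\N$.

\begin{lemma}\label{symmetric}
Suppose that $S_\infty$ acts continuously on a nonempty compact metric space $Y$, and let $H$ be its image in $\Homeo(Y)$. Then $(Y,H)$ has a finite model.
\end{lemma}

\begin{proof}
Let $(v_j)$ be dense in $Y$, and let $S_n\subseteq S_\infty$ be the group of permutations of $\{1,\dots,n\}$. Put $C_n=S_n\times\Z/n\Z$ and $\varphi_n(\sigma,j)=\sigma v_j$ for $1\leq j\leq n$. Condition (1) is clear.

Given $h\in S_\infty$, choose $\sigma_n\in S_n$ that agrees with $h$ on $\{i\leq n\mid h(i)\leq n\}$. Then $\sigma_n\to h$ in $S_\infty$, and hence uniformly as maps of $Y$. The elements $k_n=(\sigma_n,0)$ satisfy $\varphi_n(k_nc)=\sigma_n\varphi_n(c)$, which gives condition (2).
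\end{proof}

\section{Applications to the conjugacy problem}\label{Sect:App}

In view of Theorem~\ref{machine}, we have to encode each benchmark object as a quotient of a fixed space $Y$. Isomorphisms of objects must be implemented by elements of $H$, and the homeomorphism type of the quotient must determine the object.

\subsection{Compact metric spaces}\label{Subsect:compact}

Let $\Sigma\subseteq[0,1]$ be the middle-thirds Cantor set. Put
\[
Y=\Cone(Q\times\Sigma),\qquad H=\Homeo(Q\times\Sigma).
\]
This pair has a finite model by Lemma~\ref{cone}. For a nonempty closed set $K\subseteq Q$, define
\[
q_K[w,s,t]=\Big(t,\ tw,\ \tfrac12\,t\big(1-t+d(w,K)\big)s\Big)\in[0,1]\times Q\times[0,1]\cong Q .
\]
The map $K\mapsto q_K$ is continuous. The only fibres of $q_K$ with more than one point are the sets $\{w\}\times\Sigma\times\{1\}$ with $w\in K$. Write $Y_K=q_K(Y)$.

\begin{lemma}\label{decode1}
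If $Y_K$ and $Y_{K'}$ are homeomorphic, then so are $K$ and $K'$.
\end{lemma}

\begin{proof}
Let $v$ be the image of the vertex, and let $\hat K$ be the image of $K\times\Sigma\times\{1\}$. Then $\hat K$ is homeomorphic to $K$ and does not contain $v$. We claim that $\hat K\cup\{v\}$ is the set of points of $Y_K$ that have a base of connected neighbourhoods.

The images of the sets $\{t<\epsilon\}$ form such a base at $v$. For $w\in K$, consider the sets $U\times\Sigma\times(1-\epsilon,1]$, where $U$ is a convex open neighbourhood of $w$ in $Q$. They are open unions of fibres, and their images form a base at the point $\hat w\in\hat K$ corresponding to $w$. Each image is connected, because the images of the connected sets $U\times\{s\}\times(1-\epsilon,1]$ all contain $\hat w$. Finally, the complement of $\hat K\cup\{v\}$ is open and is homeomorphic to an open subset of $Q\times\Sigma\times(0,1]$. In that space every connected set has empty interior. This proves the claim.

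It follows that $K$ and $K'$ become homeomorphic once an isolated point is added to each. After composing with a transposition of two isolated points, we may assume that the homeomorphism matches the added points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $Q_0=\{w\in Q\mid w_1=0\}$, which is a copy of $Q$. We restrict attention to nonempty closed sets $K\subseteq Q_0$. The map $K\mapsto X_{q_K}$ is continuous, and its values are free minimal $G$-systems.

Suppose that $K$ and $K'$ are homeomorphic. Closed subsets of the face $Q_0$ are $Z$-sets in $Q$, and every homeomorphism between $Z$-sets of $Q$ extends to a homeomorphism of $Q$ \cite[Theorem 11.1]{Chap}. So there is $f\in\Homeo(Q)$ with $f(K)=K'$. For $h=f\times\id_\Sigma\in H$, the maps $q_K$ and $q_{K'}\circ h$ have the same fibres. By Theorem~\ref{machine}(2), the systems $X_{q_K}$ and $X_{q_{K'}}$ are conjugate.

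Conversely, suppose that these systems are conjugate. The spaces $Y_K$ and $Y_{K'}$ are uncountable, so they are homeomorphic by Theorem~\ref{machine}(3). By Lemma~\ref{decode1}, so are $K$ and $K'$. The result now follows from Theorem~\ref{benchmarks}(1).
\end{proof}

\subsection{The Cantor set}

Camerlo and Gao proved that homeomorphism of zero-dimensional compact metric spaces is Borel complete \cite{CG}. We need a version in which the spaces are quotients of one fixed $S_\infty$-space. As in \cite{FS, CG}, we describe a graph by its tree of finite tuples.

The \emph{type} of a finite tuple of vertices in a graph records its length, which entries are equal, and which entries are adjacent. We number the possible types, including that of the empty tuple, by $k\in\N$, and write $\ell(k)$ for the length of type $k$.

Let $E_k$ be the space obtained by identifying the last point of the ordinal space $\omega^k+1$ with a point of a Cantor set, and call the identified point $e_k$. Say that a point of a space is \emph{mixed} if each of its neighbourhoods is uncountable and contains an isolated point. Then $e_k$ is the only mixed point of $E_k$. In any neighbourhood of $e_k$, the points outside the perfect kernel have Cantor--Bendixson ranks exactly $0,\dots,k-1$. So the topology near $e_k$ determines $k$.

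Let $A=\N\times\N$. We think of $(v,j)\in A$ as the $j$th name of the vertex $v$. Finite sequences in $A$ will be called \emph{nodes}, and infinite sequences \emph{branches}. For every node $t$, every type $k$ with $\ell(k)=|t|$, and every $j\in\N$, take a copy $E_{t,k,j}$ of $E_k$. We say that this copy is \emph{attached to} $t$. As a set, $Y$ is the disjoint union of the nodes, the branches and all the attached copies.

For a node $t$, let $Y_t$ consist of the nodes and branches that have $t$ as an initial segment, together with all copies attached to those nodes. Give $Y$ the topology generated by the sets $Y_t$, the clopen subsets of the attached copies, and the complements of all these sets. It is Hausdorff, second countable and zero-dimensional. A base at a branch is given by the sets $Y_t$ that contain it. A base at a node $t$ is obtained by removing from $Y_t$ finitely many of the sets $E_{t,k,j}$ and $Y_{ta}$, where $a\in A$.

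The space $Y$ is compact. To see this, take a sequence in $Y_t$. If it has infinitely many terms in one set $E_{t,k,j}$, it has a convergent subsequence. If it has only finitely many terms in each $E_{t,k,j}$ and in each $Y_{ta}$, it converges to $t$. Otherwise we pass to a subsequence in some $Y_{ta}$ and repeat. If this never stops, a diagonal subsequence converges to a branch.

An element $h\in S_\infty$ acts on $A$ by $h(v,j)=(h(v),j)$, and hence on nodes and branches. We let it carry $E_{t,k,j}$ identically onto $E_{ht,k,j}$. The resulting action on $Y$ permutes the generating clopen sets, and each of these sets has an open stabilizer. So the action is continuous, and Lemma~\ref{symmetric} provides a finite model.

Now let $\Gamma$ be a graph on $\N$. For a node $t$, let $\tau_\Gamma(t)$ be the type in $\Gamma$ of the tuple named by $t$. Define $q_\Gamma:Y\to Y$ by sending all of $E_{t,k,j}$ to $t$ when $k\neq\tau_\Gamma(t)$, and fixing every other point. We have $q_\Gamma^{-1}(Y_t)=Y_t$. The preimage of a clopen subset of $E_{t,k,j}$ is either that subset or the empty set, and which case occurs depends on only finitely many edges of $\Gamma$. Hence $q_\Gamma$ is continuous and depends continuously on $\Gamma$. Moreover,
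\begin{equation}\label{equivariance}
q_{h\Gamma}\circ h=h\circ q_\Gamma\qquad(h\in S_\infty).
\end{equation}
Write $Y_\Gamma=q_\Gamma(Y)$.

\begin{lemma}\label{decode2}
If $Y_\Gamma$ and $Y_{\Gamma'}$ are homeomorphic, then $\Gamma$ and $\Gamma'$ are isomorphic.
\end{lemma}

\begin{proof}
Let $P_k\subseteq Y_\Gamma$ be the set of points $e_k$ in the copies of $E_k$ that remain in $Y_\Gamma$. Every node and every branch is a limit point of $\bigcup_kP_k$. So $\bigcup_kP_k$ consists of the isolated points of the set of mixed points, and the Cantor--Bendixson ranks near such a point determine $k$. Thus each $P_k$ is determined by the topology of $Y_\Gamma$. The same is then true of the set $N_k$ of limit points of $P_k$.

No point of an attached copy lies in $N_k$. Also, $Y_t\cap P_k=\emptyset$ if $|t|>\ell(k)$, or if $|t|=\ell(k)$ and $\tau_\Gamma(t)\neq k$. In particular, no branch lies in $N_k$. On the other hand, $t\in N_k$ when $k=\tau_\Gamma(t)$. It follows that $\bigcup_kN_k$ is the set of nodes, and that $\tau_\Gamma(t)$ is the unique type of least length in $\{k\mid t\in N_k\}$. Consequently, a homeomorphism $f:Y_\Gamma\to Y_{\Gamma'}$ restricts to a bijection of the nodes that preserves types, and hence lengths.

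Let $t$ be a node and let $v\in\N$. The nodes $t(v,j)$ converge to $t$ as $j\to\infty$. For large $j$, therefore, $f(t(v,j))$ is a node of length $|t|+1$ in $Y_{f(t)}$, so it extends $f(t)$. The same argument applies to $f^{-1}$.

Start with the empty node and use these two facts alternately. We obtain nodes $t_0,t_1,\dots$, each extending the one before, such that $f(t_{m+1})$ extends $f(t_m)$ for all $m$, and such that every vertex is eventually named both in $t_m$ and in $f(t_m)$. Since $\tau_\Gamma(t_m)=\tau_{\Gamma'}(f(t_m))$ for all $m$, matching the vertices named in corresponding positions defines an isomorphism $\Gamma\to\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Embed $Y$ in $\{0,1\}^{\N}\subseteq Q$. By Theorem~\ref{machine}(1), the map $\Gamma\mapsto X_{q_\Gamma}$ is continuous and its values are free minimal Cantor $G$-systems. If $\Gamma'=h\Gamma$, then \eqref{equivariance} shows that $q_\Gamma$ and $q_{\Gamma'}\circ h$ have the same fibres. The two systems are then conjugate by Theorem~\ref{machine}(2).

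Conversely, if the two systems are conjugate, then the uncountable spaces $Y_\Gamma$ and $Y_{\Gamma'}$ are homeomorphic by Theorem~\ref{machine}(3). Lemma~\ref{decode2} gives $\Gamma\cong\Gamma'$. The result now follows from Theorem~\ref{benchmarks}(2).
\end{proof}

\subsection{$\mathrm{C}^*$-algebras and automorphism groups}

Two homeomorphisms are \emph{flip conjugate} if the first is conjugate to the second or to its inverse.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item For minimal homeomorphisms of infinite compact metric spaces $X$, flip conjugacy is a complete orbit equivalence relation. So is isomorphism of the inclusions $C(X)\subseteq C(X)\rtimes\Z$. This remains true among the systems whose crossed products absorb the Jiang--Su algebra.
\item For minimal homeomorphisms of the Cantor set, flip conjugacy is Borel complete. So is isomorphism of the topological full groups.
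\end{enumerate}
\end{corollary}

\begin{proof}
A homeomorphism and its inverse have the same homoclinic classes. So the two reductions above, with $G=\Z$, are also reductions to flip conjugacy. Minimal homeomorphisms of infinite compact metric spaces are flip conjugate exactly when their inclusions $C(X)\subseteq C(X)\rtimes\Z$ are isomorphic \cite{Tom, BT}. On the Cantor set, this happens exactly when their topological full groups are isomorphic \cite{GPS}.

It remains to consider the crossed product of $X_q$. For $g\in\Z$, the closed set $\{gz=z_0\}\subseteq X_q$ has pairwise disjoint translates, so it is null for every invariant probability measure. Off this set, the coordinate $y(g)$ is locally constant. Since $B$ is zero-dimensional, $X_q$ has a base of open sets whose boundaries are null for all invariant measures. Hence $X_q$ has mean dimension zero \cite{LW}, and its crossed product absorbs the Jiang--Su algebra \cite{EN}.
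\end{proof}

The automorphism group of a minimal system acts freely on a compact space, so it has no nontrivial extremely amenable subgroup. There is no such restriction on its subquotients.

\begin{corollary}
For every countably infinite group $G$ there is a free minimal $G$-system $X$ such that every Polish group is a topological quotient of a closed subgroup of the automorphism group of $X$.
\end{corollary}

\begin{proof}
Let $X$ be the system \eqref{defX} for $Y=\Cone(Q)$ and $H=\Homeo(Q)$. Consider the automorphisms that preserve the part of $X$ over $z_0$ and act on it, in the coordinates \eqref{fibre}, by
\[
(c,v)\mapsto(kc,h(v))
\]
for some $k\in C$ and $h\in H$. The Polish group $C\times H$ embeds in $\Homeo(C\times Y)$ as a topological subgroup, which is therefore closed. So these automorphisms form a closed subgroup $L$ of the automorphism group of $X$.

The homomorphism $L\to H$ that records $h$ is continuous. It is onto by Proposition~\ref{lift}. By Uspenskij's theorem \cite{Usp}, every Polish group is isomorphic to a closed subgroup $H_0$ of $\Homeo(Q)$. The preimage of $H_0$ in $L$ is closed, and it maps openly onto $H_0$ by the open mapping theorem for Polish groups.
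\end{proof}

\begin{remark}
The systems of Subsection~\ref{Subsect:compact} are infinite-dimensional, and our Cantor systems are not subshifts, since they have uncountable homoclinic classes. Our results therefore do not determine the complexity of conjugacy for minimal homeomorphisms of manifolds or for minimal subshifts.
\end{remark}

\end{document}
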